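\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\roman*)}

\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbf 1}
\newcommand{\cluster}{\mathcal C}
\newcommand{\Ren}{\mathcal R}
\newcommand{\Dom}{\mathcal D}
\newcommand{\Lin}{\mathcal A}
\newcommand{\Test}{\mathcal F}
\newcommand{\Gen}{\mathcal L}
\newcommand{\Ken}{\mathcal K}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bz}{\mathbf z}
\newcommand{\bX}{\mathbf X}
\newcommand{\bY}{\mathbf Y}
\newcommand{\bC}{\mathbf C}

\begin{document}

\title[Critical scaling limits of the hierarchical random graph]{Critical scaling limits of the hierarchical random graph below the upper critical dimension}
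\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a random graph with nested communities, each made of $N$ smaller ones, which is the finite version of long-range percolation on the hierarchical lattice. Its largest critical components have size of order $n^\rho$, where $\rho\in(2/3,1)$ is a parameter. For every such $\rho$ and all large $N$, we prove that the rescaled component sizes converge throughout the critical window. The limit is described by a hyperbolic fixed point of a renormalisation map. It differs from the Erd\H{o}s--R\'enyi limit and does not depend on the structure of the smallest communities. We also prove that the exponents of the percolation probability and of the susceptibility exist, satisfy hyperscaling, and are not the mean-field ones.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The model}

In this paper we ask how far a community structure can move a critical random graph away from the Erd\H{o}s--R\'enyi Random Graph (ERRG). The simplest model with communities is the Random Intersection Graph (RIG). Federico \cite{Fed} showed that its largest critical components have size of order $n^\rho$, where $\rho\in(1/2,2/3]$ depends on the number of communities, and that after rescaling they have the same limit as in the ERRG. Thus one layer of comparable communities can change the exponent without changing the limit.

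Communities are often nested: households form neighbourhoods, which form towns, and so on. We show that in this situation both the exponent and the limit change. The model is the following.

\begin{defi}[Hierarchical random graph]
Fix an integer $N\ge2$, parameters $\rho\in(1/2,1)$ and $\beta>0$, and the law of a random graph $\Gamma$ on $q$ vertices. Let $H_0=\Gamma$. For $k\ge1$, the graph $H_k$ is obtained as follows:
\begin{itemize}
\item Take the disjoint union of $N$ independent copies of $H_{k-1}$.
\item Independently for every pair of vertices of the union, add an edge \emph{of level $k$} with probability $1-\exp(-\beta N^{-2\rho k})$.
\end{itemize}
The graph $H_k$ has $n=qN^k$ vertices. We call the model \emph{plain} if $q=1$.
\end{defi}

The graph $\Gamma$ is arbitrary; for instance it can be a RIG. In the plain model, continuing the construction forever gives an infinite graph $H_\infty$ with a transitive law, in which the copies of $H_k$ are called \emph{$k$-blocks}. Two vertices whose smallest common block has level $h$ are adjacent with probability $1-\exp(-\beta'N^{-2\rho h})$, where $\beta'=\beta/(1-N^{-2\rho})$. With $N=L^d$ and $2\rho=1+\alpha/d$, this is long-range percolation with kernel $\|x-y\|^{-d-\alpha}$ on the $d$-dimensional hierarchical lattice \cite{DG13,KMT,Hut1}. The range $\rho>2/3$ is the range $d<3\alpha$, below the upper critical dimension.

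\subsection{The phase transition in the hierarchical random graph}

Let $\theta(\beta)$ be the probability that a given vertex of $H_\infty$ lies in an infinite component, and let $\chi(\beta)$ be the expected size of its component. The threshold $\beta_c=\inf\{\beta:\theta(\beta)>0\}$ is positive and finite \cite{DG13,KMT}. We write $\cluster_1,\cluster_2,\dots$ for the components of $H_k$ in decreasing order of size, and $\ell^2_\searrow$ for the space of non-negative, non-increasing, square-summable sequences with the $\ell^2$-distance. Hutchcroft determined the order of magnitude of the critical components.

\begin{thm}[Critical component sizes \cite{Hut1,Hut2}]
Consider the plain model with $\rho\in(2/3,1)$ and $\beta=\beta_c$. The sequences $(n^{-\rho}|\cluster_i|)_{i\ge1}$ are tight in $\ell^2_\searrow$, and their subsequential limits are not identically zero. The component of a given vertex of $H_\infty$ has at least $t$ vertices with probability of order $t^{-(1-\rho)/\rho}$.
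\end{thm}

This leaves open whether the sizes converge, a question raised in \cite{Hut2}. It also leaves open the width of the critical window and the behaviour of $\theta$ and $\chi$ near $\beta_c$. To our knowledge, the existence of the corresponding exponents was not known for any $N$ and any $\rho>2/3$. We answer these questions for every $\rho\in(2/3,1)$ when $N$ is large. Our main result is the following.

\begin{thm}[Scaling limit in the critical window]\label{thm:main}
Fix $\rho\in(2/3,1)$ and $q_0\ge1$. For every $N\ge N_0(\rho,q_0)$ there are a number $\Lambda>1$ and random elements $(\bC^\lambda)_{\lambda\in\mathbb R}$ of $\ell^2_\searrow$ with the following property. For every $\Gamma$ with at most $q_0$ vertices there are constants $\beta_c,A,B>0$ such that, if $\lambda\in\mathbb R$ and $\beta=\beta_c(1+\lambda A^{-1}\Lambda^{-k})$, then as $k\to\infty$,
\begin{equation}\label{eq:main}
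\big(Bn^{-\rho}|\cluster_i|\big)_{i\ge1}\overset{d}{\to}\big(\bC_i^\lambda\big)_{i\ge1}
\end{equation}
in the $\ell^2_\searrow$-topology. Moreover:
\begin{enumerate}
\item $\Lambda=(4+o(1))N^{1-\rho}$ as $N\to\infty$.
\item $\bC_1^0$ has unbounded support, and almost surely $\sum_i\bC^0_i=\infty$ and $\sum_i(\bC^0_i)^{3/2}<\infty$.
\item In probability, $\|\bC^\lambda\|_2\to0$ as $\lambda\to-\infty$ and $\bC_1^\lambda\to\infty$ as $\lambda\to\infty$.
\end{enumerate}
\end{thm}

The number $\Lambda$ and the limits $\bC^\lambda$ do not depend on $\Gamma$, so the theorem is also a universality statement. By (iii), the critical window has width exactly of order $\Lambda^{-k}$. In the ERRG limit the sum of the $3/2$-th powers of the entries is infinite \cite{JS}, so by (ii) the law of $\bC^0$ is singular with respect to every rescaling of that limit.

The same number $\Lambda$ governs the infinite graph.

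\begin{thm}[Near-critical exponents]\label{thm:exp}
Consider the plain model with $\rho\in(2/3,1)$ and $N\ge N_0(\rho,1)$. The constant $\beta_c$ of Theorem \ref{thm:main} is the percolation threshold of $H_\infty$, and
\[
\theta(\beta)\asymp(\beta-\beta_c)^{b}\quad\text{as }\beta\downarrow\beta_c,\qquad
\chi(\beta)\asymp(\beta_c-\beta)^{-\gamma}\quad\text{as }\beta\uparrow\beta_c,
\]
where
\[
b=\frac{(1-\rho)\log N}{\log\Lambda},\qquad \gamma=\frac{(2\rho-1)\log N}{\log\Lambda}.
\]
\end{thm}

The window has width of order $n^{-1/(2b+\gamma)}$, which is the hyperscaling relation. As $N\to\infty$,
\[
b=1-\frac{\log4+o(1)}{(1-\rho)\log N},\qquad \gamma=\frac{2\rho-1}{1-\rho}\,b.
\]
In particular $b<1<\gamma$ for large $N$, whereas both exponents equal $1$ in mean-field percolation.

\subsection*{Notation}
The constants $C,c>0$, and those implicit in $O(\cdot)$, depend only on $\rho$ and $q_0$ and may change from line to line. We fix $\eta>0$, small in terms of such constants, and then take $N$ large in terms of $\rho$, $q_0$ and $\eta$. The symbol $o(1)$ refers to $N\to\infty$ and is uniform over the laws considered. The constants $C_N$, and those implicit in $O_N(\cdot)$ and $\asymp$, may also depend on $N$, $\eta$ and $\Gamma$. We write $o_k(1)$ for a quantity that vanishes as $k\to\infty$ with $N$ fixed, and $\mu(\Phi)$ for the integral of $\Phi$ against $\mu$.

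\subsection{Comparison with other models}

The limit found by Aldous \cite{Ald} for the ERRG is now known to attract many models. They include the RIG \cite{Fed,Wang}, its version with prescribed degrees under moment conditions \cite{Cla}, percolation on graphons \cite{BBBSW}, the hypercube \cite{BBN} and high-dimensional tori \cite{BN}. Inhomogeneous random graphs (IRG) with degree exponent $\tau\in(3,4)$ have different limits \cite{BHL}, which belong to the family classified by Aldous and Limic \cite{AL}. In all these cases the limit is a state of one multiplicative coalescent, and is encoded by the excursions of an explicit process. In the hierarchical graph every scale contributes, and we obtain the limit as the solution of a fixed-point equation.

\medskip
\begin{center}
\begin{tabular}{|l|c|l|}
\hline
Model & Exponent $\rho$ & Limit of the sizes\\ \hline
ERRG & $2/3$ & Brownian excursions\\
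RIG & $(1/2,2/3]$ & Brownian excursions\\
IRG, $3<\tau<4$ & $(1/2,2/3)$ & excursions of a jump process\\
Hierarchical graph & $(2/3,1)$ & renormalisation fixed point\\ \hline
\end{tabular}
\end{center}
\medskip

Non-mean-field near-critical exponents are known for site percolation on the triangular lattice through conformal invariance \cite{SW}. For hierarchical spin systems they were obtained by renormalisation \cite{BS,CE,GK}, and we follow the general scheme of those works: one unstable direction, a contraction in the others, and separate control of large fields. For spins the map acts on functions of one real variable, whereas here it acts on laws of random sequences.

The description of this map through the multiplicative coalescent is due to Hutchcroft \cite{Hut2}. The picture of a cascade of giant components for large $N$ goes back to Dawson and Gorostiza \cite{DG07}, who studied the limit $N\to\infty$. We compare laws in a metric of Zolotarev type \cite{Zol}, replacing one input at a time as in Lindeberg's method. Our proof needs $N$ to be large, and the case of small $N$ remains open.

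\subsection{Outline of the proof}

In Section \ref{sec:ren} we define the renormalisation map and state two propositions about it. The first says that, near criticality, one step of the map is a barely supercritical random graph, with one giant component and many much smaller ones. The second says that the derivative of the map has rank one, up to an error that is small enough to make all other directions contract. We then deduce the convergence in Theorem \ref{thm:main}.

The two propositions are proved in Sections \ref{sec:step} and \ref{sec:lin}. The key identity is \eqref{eq:russo}, which expresses derivatives with respect to the masses in one community through a merging operator acting on the output. In Section \ref{sec:exp} we follow the trajectories that leave the critical region, and prove Theorem \ref{thm:exp}.

\section{The renormalisation map and related objects}\label{sec:ren}

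\subsection{The renormalisation map}

A \emph{configuration} is a finite sequence $\bx$ of non-negative numbers, considered up to permutations and up to zero entries. We write $\sigma_p(\bx)=\sum_ix_i^p$, and $\bx\uplus\bx'$ for concatenation. We set
\begin{equation}
\eps=N^{\rho-1},\qquad \omega=\eps^3N=N^{3\rho-2},\qquad \kappa=\frac1{\eps^2N}=\frac\eps\omega .
\end{equation}
Since $2/3<\rho<1$, both $1/\eps$ and $\omega$ are positive powers of $N$, with $\eps>N^{-1/3}$ and $\omega<N$.

\begin{defi}[Renormalisation map]
Given $N$ configurations, called the \emph{inputs}, let $\bz$ be their concatenation. Join each pair of indices $i,j$ independently with probability $1-e^{-z_iz_j/N}$. The mass of a component is the sum of its entries. The \emph{output} $\bY=(Y_1\ge Y_2\ge\cdots)$ is the list of component masses, divided by $\eps N=N^\rho$. For a law $\mu$, we let $\Ren\mu$ be the law of the output when the inputs are independent with law $\mu$.
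\end{defi}

The definition also makes sense for laws on $\ell^2_\searrow$, and there $\Ren$ is weakly continuous, by the Feller property of the multiplicative coalescent \cite[Proposition 5]{Ald}. Let $\mu_k^\beta$ be the law of
\begin{equation}\label{eq:X}
\bX_k=\big(\upsilon_k|\cluster_i|\big)_{i\ge1},\qquad \upsilon_k=\sqrt{\beta N^{1-2\rho}}\,N^{-\rho k}.
\end{equation}
Since $\beta N^{-2\rho(k+1)}=\upsilon_k^2/N$, we have $\mu^\beta_{k+1}=\Ren\mu_k^\beta$.

A configuration can have a large effect on the output either because it has a large entry, or because it has very many tiny ones. We measure both by
\begin{equation}
M(\bx)=\sup_{\ell\ge0}\big(Q_\ell(\bx)-\ell/4\big),\qquad Q_\ell(\bx)=\sum_ix_i(1-e^{-\ell x_i}).
\end{equation}
The function $M$ is non-decreasing in each entry and $2$-Lipschitz for the $\ell^1$-distance. We have $M\le\sigma_1$, and $M(\bx)\le x_1$ whenever $\sum_{i\ge2}x_i^2\le1/4$. Taking $\ell=1$ shows that
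\begin{equation}\label{eq:M}
\max_ix_i\le C(1+M(\bx)),\qquad \sigma_2(\bx)\le C(1+M(\bx))^2 .
\end{equation}

\begin{defi}[Critical region]
For a law $\mu$, write $s_p=s_p(\mu)=\mu(\sigma_p)$ and
\[
a=a(\mu)=\frac{s_2-1}{\eps},\qquad y=y(\mu)=\frac{2a}{s_3}.
\]
Let $K=e^{2q_0}$. We define $\Dom$ as the set of finitely supported laws on configurations such that
\begin{equation}\label{eq:dom}
\mu(e^M)\le K,\qquad s_3\ge1/K,\qquad |y-1|\le\eta .
\end{equation}
\end{defi}

The set $\Dom$ is convex, and $c\le a\le C$ on it. The following proposition is proved in Section~\ref{sec:step}.

\begin{prop}[One step of the map]\label{prop:step}
Let $\mu\in\Dom$. Suppose that at most two of the $N$ inputs are deterministic, and let $M_0$ be the sum of their values of $M$. Suppose that the other inputs are independent with law $\mu$.
\begin{enumerate}
\item For each fixed $t\ge1$ and $N$ large, $\E\,e^{tM(\bY)}\le C(t)e^{2\eps M_0}$.
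\item If $M_0\le\log^2N$, then, with $D=\sum_{i\ge2}Y_i^2$,
\[
\E|Y_1-y|^4=o(1),\qquad \E D=\frac{1+o(1)}{a\omega},\qquad \E D^4\le\frac C{\omega^4},\qquad \E Y_2^4\le\frac{C\log^{36}N}{\omega^4}.
\]
\end{enumerate}
\end{prop}

Since $M(\bY)\le Y_1$ when $D\le1/4$, it follows that for $\mu\in\Dom$,
\begin{equation}\label{eq:image}
\Ren\mu(e^M)\le3,\qquad s_p(\Ren\mu)=y(\mu)^p+o(1)\quad(p=2,3).
\end{equation}
In particular $\Ren\mu$ satisfies the first two conditions in \eqref{eq:dom}. Only the third can fail.

\subsection{The linearised map}

We use test functions that are smooth and do not see a single tiny entry to first order.

\begin{defi}[Test functions]
Let $\Test^r$ be the Banach space of functions $\Phi$ on configurations that are $r$ times continuously differentiable in the entries, satisfy
\begin{equation}\label{eq:flat}
\partial_i\Phi(\bx)=0\quad\text{whenever }x_i=0,
\end{equation}
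and have finite norm $\|\Phi\|_r=\sup e^{-M(\bx)}|\partial^m\Phi(\bx)|$. The supremum is over all $\bx$ and all partial derivatives $\partial^m$ of order $0\le m\le r$, including those in zero entries. We write $\dot\Phi$ for the derivative at $x=1$ of the restriction of $\Phi$ to configurations $(x)$ with one entry. For laws $\mu,\nu$ we set
\[
\|\mu-\nu\|=\sup\{(\mu-\nu)(\Phi):\|\Phi\|_5\le1\}.
\]
\end{defi}

The functions $\sigma_2$ and $\sigma_3$ belong to every $\Test^r$, and $\dot\sigma_2=2$. On $\Dom$ we have $\|\mu-\nu\|\le2K$.

Let $\Psi_\mu(\bx)=\E\,\Phi(\bY)$, where one input equals $\bx$ and the others are independent with law $\mu$. Define
\[
\Lin_\mu\Phi=N\big(\Psi_\mu-\Psi_\mu(\varnothing)\big).
\]
Since $\Ren$ is multilinear in the laws of the inputs,
\begin{equation}\label{eq:lindeberg}
(\Ren\mu-\Ren\nu)(\Phi)=\int_0^1(\mu-\nu)\big(\Lin_{s\mu+(1-s)\nu}\Phi\big)\,ds .
\end{equation}
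The central estimate of the paper is the following, and is proved in Section \ref{sec:lin}.

\begin{prop}[Expansion of the linearised map]\label{prop:lin}
Let $\mu,\nu\in\Dom$ and $r\in\{5,10\}$. If $\|\Phi\|_r\le1$, then $\Lin_\mu\Phi\in\Test^r$ and
\begin{equation}\label{eq:expansion}
\Lin_\mu\Phi=\frac{\dot\Phi+O(\eta)}{a(\mu)\eps}\,\sigma_2+\Theta,\qquad \|\Theta\|_r\le C(|\dot\Phi|+\eta),
\end{equation}
where the coefficient of $\sigma_2$ is a number. Moreover, for all $\Phi\in\Test^{10}$,
\begin{equation}\label{eq:second}
\|(\Lin_\mu-\Lin_\nu)\Phi\|_5\le CN^2\|\mu-\nu\|\,\|\Phi\|_{10}.
\end{equation}
\end{prop}

\subsection{Proof of the scaling limit, subject to Propositions \ref{prop:step} and \ref{prop:lin}}

We first show that two trajectories either separate quickly or approach each other.

\begin{lem}[Separation or contraction]\label{lem:cone}
Suppose that $\Ren^j\mu,\Ren^j\nu\in\Dom$ for $j\le k$. Let $\delta_j=\Ren^j\mu-\Ren^j\nu$ and
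\[
u_j=|\delta_j(\sigma_2)|,\qquad w_j=\sup\{\delta_j(\Phi):\|\Phi\|_5\le1,\ \dot\Phi=0\}.
\]
There is a constant $C_1$ such that, for $j<k$:
\begin{enumerate}
\item $\|\delta_{j+1}\|\le C_1\eps^{-1}\|\delta_j\|$.
\item If $u_j\ge C_1\eps w_j$, then $u_{j+1}\ge2u_j$ and $u_{j+1}\ge w_{j+1}$.
\item If $u_j<C_1\eps w_j$, then $w_{j+1}\le w_j/2$.
\end{enumerate}
Consequently $\|\delta_k\|\le C(u_k+2^{-k})$. If both trajectories stay in $\Dom$ forever, then $\|\delta_k\|\le C2^{-k}$ for all $k$.
\end{lem}

\begin{proof}
Writing $\Phi=\frac12\dot\Phi\,\sigma_2+(\Phi-\frac12\dot\Phi\,\sigma_2)$ shows that $c(u_j+w_j)\le\|\delta_j\|\le C(u_j+w_j)$. By \eqref{eq:lindeberg}, \eqref{eq:expansion} and the convexity of $\Dom$, we get (i) and
\[
u_{j+1}\ge c\eps^{-1}u_j-C(u_j+w_j),\qquad w_{j+1}\le C\eta\,(\eps^{-1}u_j+w_j).
\]
Take $C_1\ge\max(1,4C/c)$. In case (ii), $u_{j+1}\ge cu_j/(2\eps)$ and $w_{j+1}\le2C\eta u_j/\eps$. In case (iii), $w_{j+1}\le C\eta(C_1+1)w_j$. Both claims follow because $\eta$ is small.

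Once case (ii) occurs, it occurs at all later steps. Hence either $w_k\le u_k$ or $w_k\le2^{-k}w_0$, which gives the first consequence. If the trajectories stay in $\Dom$, then $u_j$ is bounded, so case (ii) can occur only when $u_j=w_j=0$. This gives the second.
\end{proof}

\begin{lem}[Leading eigenfunction]\label{lem:eigen}
For each $\mu\in\Dom$ there are $\phi_\mu\in\Test^{10}$ and a number $\Lambda_\mu$ with
\[
\Lin_\mu\phi_\mu=\Lambda_\mu\phi_\mu,\qquad \|\phi_\mu-\sigma_2\|_{10}\le C\eta,\qquad \Lambda_\mu=\frac{2+O(\eta)}{a(\mu)\eps}.
\]
Moreover $\|\phi_\mu-\phi_\nu\|_5+|\Lambda_\mu-\Lambda_\nu|\le C_N\|\mu-\nu\|$.
\end{lem}

\begin{proof}
By \eqref{eq:expansion}, the operator $a\eps\Lin_\mu$ differs from $\Phi\mapsto\dot\Phi\,\sigma_2$ by at most $C\eta$ in operator norm, both on $\Test^5$ and on $\Test^{10}$. Let $T_\mu\phi$ be $\Lin_\mu\phi$ divided by the number that makes its dot equal to $2$. For $r=5,10$, the map $T_\mu$ is a $\frac12$-contraction of $\{\phi:\dot\phi=2,\ \|\phi-\sigma_2\|_r\le1\}$ into the ball of radius $C\eta$ around $\sigma_2$. Its fixed point is $\phi_\mu$. Finally,
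\[
\|\phi_\mu-\phi_\nu\|_5\le\tfrac12\|\phi_\mu-\phi_\nu\|_5+\|T_\mu\phi_\nu-T_\nu\phi_\nu\|_5 ,
\]
and \eqref{eq:second} bounds the last term. The bound on the eigenvalues then follows from \eqref{eq:second} as well.
\end{proof}

Next we locate the critical point. We claim that there are nested intervals $I_k=[\beta_k^-,\beta_k^+]$ such that
\begin{equation}\label{eq:intervals}
\mu_j^\beta\in\Dom\quad\text{for }\beta\in I_k,\ j\le k,\qquad\text{and}\qquad y\big(\mu_k^{\beta_k^\pm}\big)=1\pm\eta .
\end{equation}
Consider first the interval of $\beta$ on which $1\le s_2(\mu_0^\beta)\le2$. There $1/q\le\upsilon_0\le2$, so $M(\bX_0)\le2q$ and $s_3\ge\upsilon_0s_2\ge1/q$. Thus the first two conditions in \eqref{eq:dom} hold, and $y(\mu_0^\beta)$ moves continuously from $0$ to a value above $2$. Let $\beta_0^+$ be the first point at which it equals $1+\eta$, and let $\beta_0^-$ be the last earlier point at which it equals $1-\eta$.

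Given $I_k$, \eqref{eq:image} shows that the first two conditions hold for $\mu_{k+1}^\beta$ throughout $I_k$. It also shows that $y(\mu_{k+1}^\beta)$ is negative at the left endpoint and above $2$ at the right one. The same choice therefore gives $I_{k+1}$.

Fix $\beta_c\in\bigcap_kI_k$ and write $\mu_k=\mu_k^{\beta_c}$. This trajectory stays in $\Dom$ forever. If $(\mu'_k)$ is the analogous trajectory for any other admissible $\Gamma'$, possibly equal to $\Gamma$, then Lemma \ref{lem:cone} gives
\begin{equation}\label{eq:cauchy}
\|\mu_k-\mu'_{k'}\|\le C2^{-\min(k,k')}.
\end{equation}
By Lemma \ref{lem:eigen}, $\phi_k:=\phi_{\mu_k}$ converges in $\Test^5$ to some $\phi$, and $\Lambda_{\mu_k}$ converges to some $\Lambda$, both with error $O_N(2^{-k})$. Neither limit depends on $\Gamma$. By \eqref{eq:image}, $a(\mu_k)=\frac12+O(\eta)$ for $k\ge1$, so
\begin{equation}\label{eq:Lambda}
\Lambda=(4+O(\eta))/\eps .
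\end{equation}

\begin{lem}[The critical window]\label{lem:window}
We have $|\beta_k^\pm-\beta_c|\asymp\Lambda^{-k}$. There is $A>0$ such that, if $|\lambda|$ is small enough and $\beta=\beta_c(1+\lambda A^{-1}\Lambda^{-k})$, then $\beta\in I_k$ and, for every fixed $m$,
\begin{equation}\label{eq:coordinate}
(\mu^\beta_{k-m}-\mu_{k-m})(\phi)=\lambda\Lambda^{-m}+O_N(\Lambda^{-2m})+o_k(1).
\end{equation}
\end{lem}

\begin{proof}
Let $\beta\in I_k\setminus\{\beta_c\}$. For $j\le k$, put $\delta_j=\mu_j^\beta-\mu_j$ and $t_j=\delta_j(\phi_j)$. At level $0$, changing $\beta$ only multiplies at most $q_0$ bounded entries by a constant. Hence $u_0\ge|\beta/\beta_c-1|$ and $\|\delta_0\|\le Cu_0$, and case (ii) of Lemma \ref{lem:cone} occurs at every step.

It follows that $u_j\ge c\|\delta_j\|$. Since $\|\phi_j-\sigma_2\|_5\le C\eta$, we get $|t_j|\asymp u_j\asymp\|\delta_j\|$, and $t_j$ has the sign of $\delta_j(\sigma_2)$, which is that of $\beta-\beta_c$. Moreover $t_{j+1}\asymp t_j$ and $|t_j|\le C_N2^{j-k}$. By \eqref{eq:lindeberg} and \eqref{eq:second},
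\[
t_{j+1}=\delta_{j+1}(\phi_j)+O_N(2^{-j}|t_j|)=\Lambda_{\mu_j}t_j+O_N(t_j^2+2^{-j}|t_j|),
\]
that is,
\begin{equation}\label{eq:ratio}
t_{j+1}=\Lambda t_j\big(1+O_N(2^{-j}+|t_j|)\big).
\end{equation}
The errors are summable, so $t_j\asymp\Lambda^j(\beta-\beta_c)$ uniformly in $j\le k$ and $\beta\in I_k$.

Since $\mu_{k+1}\in\Dom$, \eqref{eq:image} gives $y(\mu_k)=1+o(1)$. By \eqref{eq:intervals}, we therefore have $\|\delta_k\|\asymp1$ at both endpoints of $I_k$. This proves the first claim, and shows that $|t_j|\le C_N\Lambda^{j-k}$ on $I_k$.

For fixed $i$, the number $t_i$ is a differentiable function of $\beta$. Put $A_i=\Lambda^{-i}\beta_c\,t_i'(\beta_c)$. Then $A_i\asymp1$, and \eqref{eq:ratio} gives $A_{i+1}=A_i(1+O_N(2^{-i}))$. Hence $A_i$ converges to some $A>0$. For $\beta$ as in the statement and $i$ fixed,
\[
t_i=\frac{A_i}A\lambda\Lambda^{i-k}(1+o_k(1)),\qquad
t_{k-m}=\Lambda^{k-m-i}\,t_i\big(1+O_N(2^{-i}+\Lambda^{-m})\big).
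\]
Letting $k\to\infty$ and then $i\to\infty$, and using $\phi_j\to\phi$, we obtain \eqref{eq:coordinate}.
\end{proof}

To obtain convergence in $\ell^2_\searrow$, we need to control the very small components.

\begin{lem}[Tightness]\label{lem:tight}
Let $v_k(h)$ be the expectation of $\sum_ix_i^2\ind_{\{x_i\le h\}}$ under $\mu_k^\beta$. There is $\zeta>1/2$ such that, for every $h\in(0,1)$,
\[
\limsup_{k\to\infty}\ \sup_{\beta\in I_k}v_k(h)\le C_Nh^\zeta .
\]
\end{lem}

\begin{proof}
Consider one step of the map with inputs of law $\mu_j^\beta\in\Dom$. Let $h'=N^\rho h$ and $S=N^{-1}\sum_iz_i^2\ind_{\{z_i\le h'\}}$. An output entry of size at most $h$ is a component of the graph induced by the entries $z_i\le h'$. If $S\le1/2$, counting paths shows that the squared component masses of this induced graph have expected sum at most $NS/(1-S)\le2NS$.

Using $\ell=1/(2h')$ in the definition of $M$, we find that every configuration satisfies $\sum_ix_i^2\ind_{\{x_i\le h'\}}\le3h'M(\bx)+3/8$. Hence $\P(S>1/2)\le C(h')^2$. By the Cauchy--Schwarz inequality and Proposition \ref{prop:step}(i),
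\[
v_{j+1}(h)\le2N^{1-2\rho}v_j(N^\rho h)+CN^\rho h .
\]
Define $\zeta$ by $N^{-\rho\zeta}=2N^{1-2\rho}$. Then $1/2<\zeta<1$ for large $N$, because $\rho>2/3$. Iterating the inequality $\lfloor\log(1/h)/(\rho\log N)\rfloor$ times proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, except (iii)]
Let $|\lambda|$ be small. Take two admissible graphs $\Gamma,\Gamma'$ and integers $k\le k'$, with $\beta$ and $\beta'$ given by Lemma \ref{lem:window}. Let $\delta_j$ be the difference between the law at level $j$ of the first model and the law at level $j+k'-k$ of the second. Both trajectories lie in $\Dom$ for $j\le k$. By \eqref{eq:cauchy} and \eqref{eq:coordinate},
\[
\delta_{k-m}(\phi)=O_N(\Lambda^{-2m})+o_k(1).
\]
Since $\|\phi-\sigma_2\|_5\le C\eta$, Lemma \ref{lem:cone} gives $\|\delta_j\|\le C(|\delta_j(\phi)|+2^{-j})$. Applying this at $j=k-m$, and then Lemma \ref{lem:cone}(i) $m$ times, we get
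\[
\limsup_{k\to\infty}\ \sup_{k'\ge k}\|\delta_k\|\le C_N\Big(\frac{C_1}{\eps\Lambda^2}\Big)^m .
\]
By \eqref{eq:Lambda}, the right-hand side vanishes as $m\to\infty$. Thus $\E\,\Phi(\bX_k)$ converges for every $\Phi\in\Test^5$, to a limit that does not depend on $\Gamma$.

The space $\Test^5$ contains the functions $\exp(-\sum_if(x_i))$ with $f\ge0$ smooth and compactly supported in $(0,\infty)$. These are bounded and continuous on $\ell^2_\searrow$, and they determine laws there. The laws of $\bX_k$ are tight in $\ell^2_\searrow$, by Lemma \ref{lem:tight} and because $\E\,\sigma_2(\bX_k)\le2$. Hence $\bX_k$ converges in distribution to some $\bC^\lambda$. By \eqref{eq:X}, this is \eqref{eq:main} with $B=q^\rho\sqrt{\beta_cN^{1-2\rho}}$.

For general $\lambda$, apply this result to $\lambda\Lambda^{-m}$ at level $k-m$, with $m$ large and fixed, and use the continuity of $\Ren^m$. This proves \eqref{eq:main}, and shows that $\Ren$ maps the law of $\bC^\lambda$ to the law of $\bC^{\Lambda\lambda}$.

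In particular the law of $\bC^0$ is a fixed point, and $\E\,\sigma_2(\bC^0)\ge1$ by uniform integrability. If $\P(\bC_1^0\ge x)>0$ with $x>0$, then the largest entries of all $N$ inputs exceed or equal $x$ and merge with positive probability. So $\P(\bC_1^0\ge N^{1-\rho}x)>0$, and the support is unbounded. For every $k$, the variable $\sigma_1(\bC^0)$ has the law of $N^{-\rho k}$ times a sum of $N^k$ independent copies of itself. It is therefore infinite almost surely, by the law of large numbers. Lemma \ref{lem:tight}, Fatou's lemma and a sum over dyadic $h$ give $\sigma_{3/2}(\bC^0)<\infty$. This proves (ii).

Finally, Theorem \ref{thm:exp} characterises $\Lambda$, so $\Lambda$ does not depend on $\eta$. As $\eta$ can be taken arbitrarily small, (i) follows from \eqref{eq:Lambda}.
\end{proof}

\section{The barely supercritical step}\label{sec:step}

In this section we prove Proposition \ref{prop:step}. Given $\bz$, let $\xi_i$ be independent exponential variables with rates $z_i/N$, and put
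\[
W(t)=\sum_iz_i\ind_{\{\xi_i\le t\}} .
\]
We use two standard encodings of the graph by $W$.

\subsection{Exponential moments}

\begin{proof}[Proof of Proposition \ref{prop:step}(i)]
For an integer $\ell\ge1$, select each entry $Y_j$ independently with probability $1-e^{-\ell Y_j}$, and let $G_\ell$ be the sum of the selected entries. Then $\E[G_\ell\mid\bY]=Q_\ell(\bY)$. Rounding $\ell$ up in the definition of $M$ and using Jensen's inequality, we get
\begin{equation}\label{eq:MG}
\E\,e^{tM(\bY)}\le e^{t/4}\sum_{\ell\ge1}e^{-t\ell/4}\,\E\,e^{tG_\ell}.
\end{equation}
It is enough to find a constant $m_0\ge1$ such that
\begin{equation}\label{eq:Gtail}
\P(G_\ell>m)\le e^{2\eps M_0-\omega m}\qquad\text{for all }m\ge\max(m_0,\ell/8).
\end{equation}
Indeed, for $\omega\ge2t$ this gives $\E\,e^{tG_\ell}\le C(t)e^{t\ell/8+2\eps M_0}$, and the sum in \eqref{eq:MG} converges.

The variable $\eps NG_\ell$ is the total mass connected to an extra vertex of mass $\ell/\eps$. Explore from this vertex, as in Sellke's construction \cite{Sel}: an entry $i$ is found as soon as $\xi_i$ is at most $\ell/\eps$ plus the mass found so far. This shows that
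\[
\P(G_\ell>m)\le\P\big(W(N\tau)>\eps Nm\big),\qquad \tau=\eps(m+\kappa\ell).
\]
For $m$ as in \eqref{eq:Gtail}, we have $\eps\le\eps m\le\tau\le\eps m(1+\eps)$.

If $s\ge0$ and $1-e^{-s}\le p\le1$, then $1+(e^s-1)p\le\exp(sp(1+\min(s,1)))$. We apply this with $s=\eps z_i$ and $p=1-e^{-\tau z_i}$. Chernoff's bound becomes
\begin{equation}\label{eq:chernoff}
\P(G_\ell>m)\le e^{-\eps^2Nm}\prod_{\text{inputs }\bX}\E\,e^{V(\bX)},\qquad
V(\bx)=\eps Q_\tau(\bx)\big(1+\min(\eps\max_ix_i,1)\big).
\end{equation}
Note that $V\le2\eps(M+\tau/4)$. Let $\tau_0=20\log K$.

If $\tau>\tau_0$, we use $\mu(e^{2\eps M})\le K^{2\eps}$. The logarithm of the right-hand side of \eqref{eq:chernoff} is then at most
\[
-\eps^2Nm+\tfrac35\eps N\tau+2\eps M_0\le-\omega m+2\eps M_0 .
\]

If $\tau\le\tau_0$, we use $Q_\tau\le\tau\sigma_2$, \eqref{eq:M} and $e^V\le1+V+V^2e^V$. These give
\[
\log\mu(e^V)\le\eps\mu(Q_\tau)+C\eps^2\tau .
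\]
Since $1-e^{-s}\le s-s^2/(2+s)$, the Cauchy--Schwarz inequality gives
\[
\mu(Q_\tau)\le\tau s_2-\tau^2\frac{s_3^2}{2s_3+\tau_0s_4}\le\tau(1+C\eps-c\tau).
\]
The logarithm of the right-hand side of \eqref{eq:chernoff} is therefore at most $\omega m(C-cm)+2\eps M_0$. This proves \eqref{eq:Gtail} if $m_0$ is large.
\end{proof}

\subsection{The giant component and the remaining components}

\begin{proof}[Proof of Proposition \ref{prop:step}(ii)]
By part (i) and the Cauchy--Schwarz inequality, an event of probability $O(N^{-10})$ contributes $O(N^{-5})$ to each expectation in the statement. We may therefore discard such events.

Let $S_p=\sigma_p(\bz)/N$. By \eqref{eq:M}, \eqref{eq:dom} and Rosenthal's inequality, we may condition on inputs with
\[
\max_iz_i\le C\log^2N,\qquad |S_p-s_p|\le N^{-2/5}\quad(2\le p\le5).
\]
In particular $S_2=1+(a+o(1))\eps$.

\emph{The giant component.} The component masses have the law of the lengths of the excursions of $W(t)-t$ above its running infimum \cite{AL,Lim}. Put
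\[
Z(u)=\frac{W(\eps Nu)-\eps Nu}{\eps^2N},\qquad 0\le u\le2 .
\]
Taylor's formula gives $\E Z(u)=\frac12s_3u(y-u+o(1))$. The variable $Z(u)$ has variance at most $Cu/\omega$, and is a sum of independent terms whose ranges are at most $C\omega^{-1}\log^2N$. We apply Bernstein's inequality on a grid of mesh $N^{-2}$, and use the monotonicity of $W$ between grid points. Outside a negligible event,
\[
|Z(u)-\E Z(u)|\le C\log^4N\,\big(\sqrt{u/\omega}+1/\omega\big)\qquad\text{for all }u\le2 .
\]

Let $h=\omega^{-1}\log^9N$. Then $|Z|\le Ch$ on $[0,h]$, and $Z(u)=\frac12s_3u(y-u+o(1))$ on $[h,2]$. Hence the excursion of $Z$ that contains the time $y/2$ starts before $h$ and ends at a time $T=y+o(1)$. It gives an output entry $y+o(1)$. The earlier excursions give entries whose sum is at most $h$, so they contribute at most $h^2=o(1/\omega)$ to $D$.

\emph{The remaining components.} The time $T$ is a stopping time. By lack of memory, given the past, the later excursions describe the same random graph on the remaining indices $\{i:\xi_i>\eps NT\}$. Let $S'_p$ be the analogue of $S_p$ for these indices. Bernstein's inequality, applied to $\sum_iz_i^2\ind_{\{\xi_i\le t\}}$, allows us to assume that
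\[
S_2'=S_2-\eps(ys_3+o(1))=1-(a+o(1))\eps .
\]

We now work in this remaining graph. Let $m_i$ be the mass of the component of $i$, and let $\Sigma_p$ be the sum of the $p$-th powers of the component masses. The component of $i$ is dominated by a branching process in which $j$ has a Poisson number of children $l$, with mean $z_jz_l/N$. By induction on the number of generations,
\[
\E\,e^{sm_i}\le e^{\psi z_i}\qquad\text{whenever}\qquad s+\frac1N\sum_jz_j(e^{\psi z_j}-1)\le\psi .
\]
The sum divided by $N$ is at most $\psi S_2'+\psi^2S_3'$ when $\psi\max_jz_j\le1$. So we can take $\psi=c\eps$ and $s=c'\eps^2$, and we obtain
\begin{equation}\label{eq:sub}
\E[e^{c'\eps^2m_i}-1]\le C\eps z_i,\qquad \E\Sigma_{p+1}=\sum_iz_i\E m_i^p\le CN\eps^{1-2p}\quad(1\le p\le7).
\end{equation}

By the first bound and Markov's inequality, outside a negligible event no remaining component gives an output entry above $h$. This proves the claims on $Y_1$ and $Y_2$. The second bound says that $(\eps N)^{-p-1}\E\Sigma_{p+1}\le C\omega^{-p}$. By the BK inequality \cite{BK}, $\E\Sigma_2^4$ is at most the sum, over the partitions of $\{1,2,3,4\}$, of the product of $\E\Sigma_{2|P|}$ over the parts $P$. This gives $\E D^4\le C\omega^{-4}$.

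It remains to compute $\E\Sigma_2$. Let $m$ range over the component masses of the graph with $i$ removed. Then
\[
\E m_i=z_i+\E\sum m\,(1-e^{-z_im/N}),\qquad \Sigma_2-m_i^2\le\sum m^2\le\Sigma_2 .
\]
Multiplying by $z_i$, summing over $i$ and using \eqref{eq:sub}, we find
\[
\big|(1-S_2')\E\Sigma_2-NS_2'\big|\le\frac1N\sum_iz_i^2\E m_i^2+\frac{S_3'}{2N}\E\Sigma_3\le C\eps^{-3}=o(N).
\]
Hence $\E\Sigma_2=(1+o(1))N/(a\eps)$. Dividing by $(\eps N)^2$ gives the claim on $\E D$.
\end{proof}

\section{Expansion of the linearised map}\label{sec:lin}

In this section we prove Proposition \ref{prop:lin}. We fix $\mu\in\Dom$, $r\in\{5,10\}$ and $\Phi$ with $\|\Phi\|_r\le1$, and we write $\Psi=\Psi_\mu$. Since $\mu$ has finite support, all expectations are finite sums, and $\Psi$ is $r$ times continuously differentiable.

\subsection{The merging operator}

A \emph{marked configuration} is a configuration $\by$ together with at most $r$ labelled marks, each placed on an entry. A marked entry may be zero. For a function $f$ of marked configurations, let $\nabla_{j\to l}f$ be the change in $f$ when the mass and the marks of entry $j$ are moved to entry $l$. If the mark $i$ is on entry $l$, we set
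\[
\Gen_if=\kappa\,\partial_lf+\sum_{j\ne l}y_j\nabla_{j\to l}f .
\]

Suppose that one input is $\bx$, and place the mark $i$ on the output entry that contains $x_i$. Increasing $x_i$ has two effects. It increases the marked entry at rate $1/(\eps N)=\eps\kappa$. It also adds an edge from $i$ to the component with output mass $Y_j$ at rate $\eps Y_j$. By Russo's formula, $\partial_{x_i}\E f(\bY)=\eps\,\E\,\Gen_if(\bY)$. Iterating,
\begin{equation}\label{eq:russo}
\partial_{i_1}\cdots\partial_{i_m}\Psi(\bx)=\eps^m\,\E\big[\Gen_{i_1}\cdots\Gen_{i_m}\Phi(\bY)\big],\qquad m\le r .
\end{equation}
If $x_i=0$, the marked entry is zero, and then $\Gen_i\Phi=0$ by \eqref{eq:flat}. Hence $\Psi$ satisfies \eqref{eq:flat}.

We call $f$ \emph{$s$-tame} if, for every placement of the marks, $f$ and its partial derivatives of order at most $s$ are bounded by $Ce^{CM(\by)}$. Moving any part of one entry to another changes $M$ by at most $C(1+M)$, by \eqref{eq:M}. Bounds of this form are therefore preserved by such moves, and they absorb factors $\sigma_2(\by)$ and $\max_jy_j$.

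For $\by$ in decreasing order, put
\[
\Delta(\by)=\kappa+y_2+\sum_{j\ge2}y_j^2 .
\]

\begin{lem}[Bounds on the merging operator]\label{lem:merge}
If $f$ is $s$-tame with $s\ge1$, then $\Gen_if$ is $(s-1)$-tame. Moreover, for $1\le m\le r$,
\begin{equation}\label{eq:gain}
|\Gen_{i_1}\cdots\Gen_{i_m}\Phi|\le C\Delta e^{CM}.
\end{equation}
\end{lem}

\begin{proof}
Apply a derivative $\partial$ of order at most $s-1$ to $\Gen_if$. If the entry $j$ is unmarked and is not differentiated, its term becomes $y_j\nabla_{j\to l}\partial f$. By the mean value theorem, this is at most $Cy_j^2e^{CM}$ in absolute value, and these bounds can be summed over $j$. There are boundedly many other terms, and each is at most $Ce^{CM}$. This proves the first claim.

We prove \eqref{eq:gain} by induction on $m$. The function $f=\Gen_{i_2}\cdots\Gen_{i_m}\Phi$ is $1$-tame. Consider the terms of $\Gen_{i_1}f$, omitting a factor $Ce^{CM}$ from each bound. The derivative term is at most $\kappa$. An unmarked entry $j\ge2$ contributes at most $y_j^2$. Each of the boundedly many marked entries $j\ge2$ contributes at most $y_2$.

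If $l\ne1$, there is one more term, $y_1\nabla_{1\to l}f$. For $m=1$ we have $f=\Phi$, and by symmetry we may move the entry $l$ to the entry $1$ instead. The term is then at most $y_l\le y_2$. For $m\ge2$ we apply the induction hypothesis to each of the two values of $f$, since merging an entry with the largest one does not increase $\Delta$.
\end{proof}

The factor $\Delta$ in \eqref{eq:gain} is what makes the map contract. It expresses the fact that edges from an input to the giant component have little effect unless they bring other components with them.

\subsection{The remainder}

We claim that, for $1\le m\le r$,
\begin{equation}\label{eq:deriv}
N|\partial^m\Psi(\bx)|\le C\eps^{m-3}(\log N)^9\,e^{M(\bx)/2}.
\end{equation}
By \eqref{eq:russo} and \eqref{eq:gain}, the left-hand side is at most $C\eps^{m-3}\omega\,\E[\Delta(\bY)e^{CM(\bY)}]$. If $M(\bx)\le\log^2N$, the claim follows from both parts of Proposition \ref{prop:step} and the Cauchy--Schwarz inequality. Otherwise, part (i) bounds the expectation by $Ce^{2\eps M(\bx)}$, and $\omega\le e^{M(\bx)/4}$.

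Let $c_2$ and $c_3$ be the coefficients of $x^2$ and $x^3$ in the Taylor expansion of $x\mapsto\Psi((x))$ at $0$, and define $R$ by
\begin{equation}\label{eq:taylor}
\Lin_\mu\Phi=Nc_2\sigma_2+Nc_3\sigma_3+R .
\end{equation}

\begin{lem}[The remainder is small]\label{lem:rem}
We have $\|R\|_r\le C\eps\log^9N$.
\end{lem}

\begin{proof}
The function $R$ satisfies \eqref{eq:flat}. Fix $\bx$, and let $B_m$ be the supremum of the derivatives of $R$ of order $m$ over the configurations that are entrywise at most $\bx$. For $4\le m\le r$, \eqref{eq:deriv} gives $B_m\le C\eps(\log N)^9e^{M(\bx)/2}$.

A derivative in which some index $j$ appears exactly once vanishes when $x_j=0$. If it has order $m\le3$, it is therefore at most $x_jB_{m+1}$.

The other derivatives of order at most $3$ are $\partial_i^mR$ with $m\in\{0,2,3\}$, and they vanish at the empty configuration. To reach $\bx$, we first raise the entry $i$ and then the other entries, one at a time. By \eqref{eq:flat}, raising an entry $j\ne i$ changes $\partial_i^mR$ by at most $x_j^2B_{m+2}$. Hence, for $m\le3$,
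\[
B_m\le\big(\max_ix_i\big)B_{m+1}+\sigma_2(\bx)B_{m+2}.
\]
Since $r\ge5$, we can apply this for $m=3,2,1,0$ in turn. The claim follows from \eqref{eq:M}.
\end{proof}

\subsection{The two leading coefficients}

\begin{lem}[Leading coefficients]\label{lem:coef}
We have
\[
Nc_2=\frac{\dot\Phi+O(\eta)}{a\eps},\qquad Nc_3=-\frac{\dot\Phi+O(\eta)}{2a}.
\]
\end{lem}

\begin{proof}
Let $\bY$ be the output when one input is empty, and condition on $\bY$. Add a marked vertex of mass $x=u/\eps$, and let $F(u)$ be the conditional expectation of $\Phi$ at the new output. The new vertex is joined to $Y_1$ with probability $1-e^{-uY_1}$, independently of its other edges. Hence
\begin{equation}\label{eq:split}
F(u)=F_0(u)+(1-e^{-uY_1})\big(F_1(u)-F_0(u)\big),
\end{equation}
where $F_1$ and $F_0$ are the expectations given that this edge is present and absent, respectively.

Let $\Ken$ be the operator $\Gen$ with the term $j=1$ omitted. As in \eqref{eq:russo}, the $m$-th derivatives of $F_1$ and $F_0$ at $0$ equal $\Ken^m\Phi(\bY)$. For $F_1$ the mark is on the entry $1$, and for $F_0$ it is on an additional zero entry. In the next two paragraphs, $\Delta=\Delta(\bY)$ and the error terms omit a factor $Ce^{CM(\bY)}$.

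Clearly $F_0(0)=F_1(0)$ and $F_0'(0)=0$. By \eqref{eq:flat} and Taylor's formula, $\nabla_{j\to1}\Phi=Y_j\partial_1\Phi+O(Y_j^2)$. Since $\sum_{j\ge2}Y_j^3\le\Delta^2$,
\[
F_1'(0)=(\kappa+D)\,\partial_1\Phi(\bY)+O(\Delta^2).
\]

Next let $f$ be $2$-tame. In a first derivative of $\Ken f$, the derivative term is $O(\kappa)$, the term of a differentiated entry $j$ is $O(y_j)$, and the term of any other entry $j$ is $O(y_j^2)$. So the first derivatives of $\Ken f$ are $O(\Delta)$. This remains true after mass is moved from an entry $j\ge2$ to the marked entry, because the sum in $\Ken$ involves neither the marked entry nor the entry $1$. By the mean value theorem,
\[
\Ken^2f=O(\kappa\Delta+D\Delta)=O(\Delta^2).
\]
We apply this to $f=\Phi$ and to $f=\Ken\Phi$, which is $2$-tame by the proof of Lemma \ref{lem:merge}. It follows that the second and third derivatives of $F_0$ and $F_1$ at $0$ are $O(\Delta^2)$. By \eqref{eq:split},
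\[
F''(0)=2Y_1(\kappa+D)\partial_1\Phi(\bY)+O(\Delta^2),\qquad
F'''(0)=-3Y_1^2(\kappa+D)\partial_1\Phi(\bY)+O(\Delta^2).
\]

We now take expectations. Removing the entries $j\ge2$ one at a time and using \eqref{eq:flat}, we see that for $p=1,2$,
\[
|Y_1^p\partial_1\Phi(\bY)-\dot\Phi|\le C(|Y_1-1|+D)e^{CM(\bY)} .
\]
Recall that $|y-1|\le\eta$ and $\kappa=o(1/\omega)$. Proposition \ref{prop:step} and H\"older's inequality then give
\[
\E\big[Y_1^p(\kappa+D)\partial_1\Phi(\bY)\big]=\frac{\dot\Phi+O(\eta)}{a\omega},\qquad \E\big[\Delta^2e^{CM(\bY)}\big]=o(1/\omega).
\]
The claim follows, since $c_2=\eps^2\E F''(0)/2$, $c_3=\eps^3\E F'''(0)/6$ and $N\eps^3=\omega$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lin}]
The expansion \eqref{eq:expansion} follows from \eqref{eq:taylor} and Lemmas \ref{lem:rem} and \ref{lem:coef}.

For \eqref{eq:second}, let $\Psi^{(2)}_\mu(\bx,\bx')=\E\,\Phi(\bY)$, where two inputs equal $\bx$ and $\bx'$ and the others have law $\mu$. As in \eqref{eq:lindeberg},
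\[
\Psi_\mu(\bx)-\Psi_\nu(\bx)=(N-1)\int_0^1(\mu-\nu)\big(\Psi^{(2)}_{s\mu+(1-s)\nu}(\bx,\cdot)\big)\,ds .
\]
The identity \eqref{eq:russo} and the property \eqref{eq:flat} hold for $\Psi^{(2)}$ in the entries of both arguments. By Lemma \ref{lem:merge} and Proposition \ref{prop:step}(i), its derivatives of total order at most $10$ are bounded by $C\|\Phi\|_{10}e^{M(\bx)+M(\bx')}$. So each derivative in $\bx$ of order at most $5$ is an element of $\Test^5$ as a function of $\bx'$, with norm at most $C\|\Phi\|_{10}e^{M(\bx)}$. This proves \eqref{eq:second}.
\end{proof}

\section{Critical exponents of the infinite graph}\label{sec:exp}

In this section we consider the plain model. Let $\chi_k(\beta)$ be the expected size of the component of a given vertex in $H_k$. Let $J_k=\beta\sum_{j>k}N^{(1-2\rho)j}$, which bounds the total rate of the edges of level above $k$ at a vertex. By \eqref{eq:X},
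\begin{equation}\label{eq:units}
\chi_k=\frac{s_2(\mu_k^\beta)}{\upsilon_k^2N^k},\qquad J_k=\frac{\upsilon_k^2N^k}{1-N^{1-2\rho}} .
\end{equation}
We estimate $\chi$ and $\theta$ at the endpoints of the intervals $I_k$.

\begin{lem}[Subcritical exit]\label{lem:subexit}
We have $\chi(\beta_k^-)\asymp N^{(2\rho-1)k}$.
\end{lem}

\begin{proof}
Let $\beta=\beta_k^-$. The lower bound follows from $\chi\ge\chi_k$ and \eqref{eq:units}. By \eqref{eq:image} and \eqref{eq:intervals}, $s_2(\mu^\beta_{k+1})\le1-\eta$, so $\chi_{k+1}J_{k+1}\le1-\eta/2$.

A path that starts at a given vertex and ends outside its component in $H_{k+1}$ leaves that component for the last time along an edge of level above $k+1$. Conditioning on the component, we get $\chi_l\le\chi_{k+1}+\chi_{k+1}J_{k+1}\chi_l$ for every $l>k$. Letting $l\to\infty$ gives $\chi\le2\chi_{k+1}/\eta$.
\end{proof}

\begin{lem}[Supercritical exit]\label{lem:supexit}
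We have $\theta(\beta_k^+)\asymp N^{(\rho-1)k}$. Moreover, there are numbers $x_j\to\infty$, not depending on $k$, such that at $\beta=\beta_k^+$ the largest entry of $\bX_{k+2+j}$ is at least $x_j$ with probability at least $1-2^{-j-3}$.
\end{lem}

\begin{proof}
Let $\beta=\beta_k^+$. For the upper bound, condition on the component $\cluster$ of a given vertex in its $k$-block. This vertex is connected to infinity only if an edge of level above $k$ joins $\cluster$ to an infinite component of the complement of $\cluster$. The total rate of such edges has expectation at most $|\cluster|J_k\theta$. By Jensen's inequality,
\[
\theta\le\E\big[1-e^{-|\cluster|J_k\theta}\big].
\]
Put $\tilde\theta=\upsilon_kN^k\theta$. By \eqref{eq:units}, the last inequality implies
\[
\tilde\theta\le\mu_k^\beta(Q_{2\tilde\theta})\le\mu_k^\beta(M)+\tilde\theta/2 .
\]
Hence $\tilde\theta\le2\log K$, which is the upper bound.

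For the lower bound, Proposition \ref{prop:step} shows that the largest entry of $\bX_{k+1}$ is at least $1+\eta/2$ with probability $1-o(1)$. At the next level, such entries are joined in pairs with probability at least $1-e^{-(1+\eta)/N}$. They therefore contain a supercritical ERRG. So, with probability $1-o(1)$, the largest entry of $\bX_{k+2}$ is at least $x_0=c(\eta)/\eps$, for some $c(\eta)>0$.

Call a $(k+2)$-block \emph{good} if this happens, and call its largest component its \emph{core}. Call a higher block good if at least half of its $N$ sub-blocks are good, and the edges of its own level between their cores connect all these cores. Its core is then the component that contains them.

In the units of \eqref{eq:X}, the core of a good $(k+2+j)$-block has mass at least $x_j=x_0(2\eps)^{-j}$. Let $\pi_j$ be the probability that such a block is not good. A union bound over the sets of bad sub-blocks, and over the cuts between the cores, gives
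\[
\pi_{j+1}\le2^N\pi_j^{N/2}+\sum_{i\ge1}\big(Ne^{-x_j^2/4}\big)^i .
\]
For large $N$, it follows by induction that $\pi_j\le2^{-j-3}$.

With probability at least $3/4$, a given $(k+2)$-block and all the blocks containing it are good. In that case its core lies in an infinite component. By transitivity, $\theta N^{k+2}\ge\frac34x_0/\upsilon_{k+2}$, which is the lower bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exp}]
By Lemma \ref{lem:window}, $|\beta_k^\pm-\beta_c|\asymp\Lambda^{-k}$. Since $\chi(\beta_k^-)<\infty$ and $\theta(\beta_k^+)>0$, the point $\beta_c$ is the percolation threshold. If $\beta_{k+1}^+\le\beta\le\beta_k^+$, monotonicity and Lemma \ref{lem:supexit} give
\[
\theta(\beta)\asymp N^{(\rho-1)k}=\Lambda^{-bk}\asymp(\beta-\beta_c)^b .
\]
In the same way, Lemma \ref{lem:subexit} gives $\chi(\beta)\asymp(\beta_c-\beta)^{-\gamma}$ for $\beta_k^-\le\beta\le\beta_{k+1}^-$.
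\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(iii)]
The limits do not depend on $\Gamma$, so we may use the plain model. Fix $j\ge2$ and let $\beta=\beta_c(1+\lambda A^{-1}\Lambda^{-k})$.

If $\lambda\le-C_N\Lambda^j$, then $\beta\le\beta^-_{k-j}$ for large $k$. By \eqref{eq:units} and Lemma \ref{lem:subexit}, $\E\,\sigma_2(\bX_k)\le C_NN^{(1-2\rho)j}$, and Fatou's lemma gives the same bound for $\bC^\lambda$.

If $\lambda\ge C_N\Lambda^j$, then $\beta\ge\beta^+_{k-j}$ for large $k$. By monotonicity and Lemma \ref{lem:supexit}, $\P(\bC_1^\lambda\ge x_{j-2})\ge1-2^{-j-1}$. Letting $j\to\infty$ proves both claims.
\end{proof}

\end{document}
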